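\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}
\newcommand{\matH}{\mathbb{H}}
\newcommand{\matS}{\mathbb{S}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}
\title{Hyperbolic manifolds of non-arithmetic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In every dimension $n\geq14$ congruent to $4$ or $6$ modulo $8$, we build hyperbolic $n$-manifolds whose volume is not the volume of any arithmetic manifold or orbifold.
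Among cusped manifolds this is the typical behaviour: the cusped arithmetic manifolds account for less than $1\%$ of the volumes in dimension $14$, and the proportion tends to zero along these dimensions.
We also show that, for every even $n\geq 4$, all the large multiples of an explicit product of Bernoulli numerators are, up to sign, Euler characteristics of hyperbolic $n$-manifolds.
\end{abstract}

\section{Introduction}
By a \emph{hyperbolic manifold} we mean a connected, complete Riemannian manifold of finite volume and constant curvature $-1$, orientable or not. It is \emph{cusped} if it is not compact.

In even dimension $n$, the Gauss-Bonnet formula says that the normalised volume
$$\nu(M)=\frac{2\,\Vol(M)}{\Vol(\matS^n)}$$
equals the positive integer $|\chi(M)|$. Two basic problems are to find which integers occur, and to understand how the answer depends on arithmeticity.

In dimension two, every volume is attained by an arithmetic surface. Dimension three is very different: arithmetic volumes form a discrete set \cite{Borel}, while volumes accumulate because of Dehn filling, so the volume alone often shows that a $3$-manifold is non-arithmetic. This argument is not available for $n\geq4$, where all the volumes form a discrete set \cite{Wang}.

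In dimension four, Ratcliffe and Tschantz \cite{RT00} realised every positive integer by a cusped arithmetic manifold. The value $\nu=1$ is attained by arithmetic manifolds in dimension six as well \cite{ERT}. Riolo and Slavich \cite{RS} asked how small a non-arithmetic $4$-manifold can be, and reached $\chi=3$ by gluing two incommensurable pieces with the method of Gromov and Piatetski-Shapiro \cite{GPS}. In general, the volume of such a hybrid is a rational combination of arithmetic volumes \cite{Em17,EM}. As far as we know, no hyperbolic manifold of dimension $n\geq4$ was known to have a volume different from those of all arithmetic $n$-manifolds. Our main result provides examples.

\begin{teo}\label{teo:main}
Let $n\geq14$ be congruent to $4$ or $6$ modulo $8$. There are infinitely many orientable cusped hyperbolic $n$-manifolds whose volume is not an integer multiple of the volume of any arithmetic hyperbolic $n$-orbifold, closed or cusped.
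\end{teo}

Within the class of cusped manifolds, we can say how frequent the phenomenon is. Let $V_n(X)$ be the number of integers up to $X$ of the form $\nu(M)$, with $M$ a cusped hyperbolic $n$-manifold. Let $A_n(X)$ be the number of those for which $M$ can be chosen cusped and arithmetic.

\begin{teo}\label{teo:density}
Set $\varepsilon_n=\limsup_{X\to\infty}A_n(X)/V_n(X)$. Then $\varepsilon_{14}<1/100$, and $\varepsilon_n\to0$ as $n\to\infty$ with $n\equiv4,6 \pmod 8$.
\end{teo}

There is also a version of Theorem \ref{teo:main} for closed manifolds.

\begin{teo}\label{teo:closed}
Let $n\equiv2\pmod4$ be sufficiently large. There are infinitely many orientable closed hyperbolic $n$-manifolds whose volume is not an integer multiple of the volume of any closed arithmetic hyperbolic $n$-orbifold.
\end{teo}

These theorems come from a construction of manifolds with prescribed volume, which works in all even dimensions. Let $N_n$ be the product of the numerators of $|\zeta(-1)|,|\zeta(-3)|,\ldots,|\zeta(1-n)|$. For instance, $N_{12}=N_{14}=691$.

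\begin{teo}\label{teo:spectrum}
For every even $n\geq4$, every sufficiently large multiple of $N_n$ is the normalised volume of a cusped hyperbolic $n$-manifold.
\end{teo}

The idea behind Theorem \ref{teo:main} is the following. When $n\equiv 4,6\pmod 8$, Hilbert reciprocity forces a rational quadratic form of signature $(n,1)$ to ramify at some prime $\ell$. This prime contributes a large factor to the Euler characteristic of every manifold in the commensurability class: in dimension $14$ the factor is $127$ for $\ell=2$, and $1093$ for $\ell=3$. Each class has such a factor, but no factor is common to all the classes. Interbreeding adds volumes from different classes, and so it produces values free of all these factors.

The geometric tools are well known. Embedding a hypersurface in a congruence cover goes back to Millson \cite{Mil}, and the use of separability to make hypersurfaces disjoint to Agol \cite{Agol}; see also \cite{BT,BHW,KRS}. Gluings of many arithmetic pieces were studied in \cite{Rai,GL}. What we add is exact control of the volume, although we know nothing about the degrees of the covers given by separability. On the arithmetic side, we use Prasad's formula as in \cite{Bel,BE,Em14}.

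We do not determine the volume spectrum completely, since we do not know whether $N_n$ divides the Euler characteristic of every hyperbolic $n$-manifold. Our method gives no non-arithmetic volumes when $n$ is odd or divisible by $8$, and says nothing about minimal volumes. In particular, the least volume of a closed hyperbolic $4$-manifold, discussed in \cite{RS,RSS}, is not addressed here.

The paper is organised in three further sections. In Section \ref{sec:arith} we study the divisors of arithmetic volumes. In Section \ref{sec:gluing} we build the manifolds and prove Theorem \ref{teo:spectrum}. Theorems \ref{teo:main}, \ref{teo:density} and \ref{teo:closed} are proved in Section \ref{sec:nonarith}.

\section{Arithmetic volumes}\label{sec:arith}
In this section we recall the volume formula. We then find a divisor that no arithmetic volume can avoid, and bound the greatest common divisor of these volumes. From now on $n=2m\geq4$, and $v_p$ is the $p$-adic valuation.

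\subsection{The volume formula}
Let $k\subset\matR$ be a totally real number field, of degree $e$, discriminant $D_k$ and class number $h_k$. A quadratic form $f$ over $k$ is \emph{admissible} if it has signature $(n,1)$ and its other Galois conjugates are positive definite. As $n+1$ is odd, the projective action identifies $\SO(f)(\matR)$ with $\mathrm{Isom}(\matH^n)$. Up to conjugation, the arithmetic lattices are the subgroups of $\SO(f)(k)$ commensurable with $\SO(f,\calO_k)$, for some $k$ and some admissible $f$. We say that the quotient orbifold is \emph{defined over $k$}. It is cusped precisely when $k=\matQ$.

Set
$$Z_k=\prod_{i=1}^m|\zeta_k(1-2i)|\in\matQ,\qquad c_i=\frac{2\,(2i-1)!}{(2\pi)^{2i}},\qquad C_m=c_1\cdots c_m.$$
The functional equation reads
\begin{equation}\label{eq:fe}
|\zeta_k(1-2i)|=D_k^{2i-1/2}\,c_i^e\,\zeta_k(2i).
\end{equation}
We note that $\prod_{i\geq1}\zeta(2i)<2$, and that $c_i>1/50$ for $i\geq6$.

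A coherent collection $P=(P_v)$ of parahoric subgroups of the groups $\Spin(f)(k_v)$ defines a principal arithmetic lattice $\Lambda_P=\Spin(f)(k)\cap\prod_vP_v$. Let $T$ be the finite set of finite places where $P_v$ is not hyperspecial, and let $q_v$ be the order of the residue field at $v$. We use the following results of Prasad \cite{Pra} and Borel and Prasad \cite{BP}, made explicit for these groups in \cite[Section 3]{Bel} and \cite[Section 2]{Em14}.

\begin{teo}[Prasad, Borel-Prasad]\label{teo:prasad}
We have
$$|\chi(\Lambda_P)|=2^{1-em}Z_k\prod_{v\in T}\lambda_v,\qquad \lambda_v=\frac{\prod_{i=1}^m(q_v^{2i}-1)}{|M_v|'},$$
where $|M_v|'$ is the part prime to $q_v$ of the order of the reductive quotient of $P_v$. For $v\in T$, the number $\lambda_v$ is an integer and $\lambda_v\geq q_v^m-1$.

Every arithmetic lattice of $\Spin(f)(\matR)$ in this commensurability class lies in the normaliser of some $\Lambda_P$, whose index in the normaliser is a power of two $2^s\leq2^{e+1}4^{|T|}h_k$.
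\end{teo}

\begin{defn}
A \emph{basic value} over $k$ is the absolute Euler characteristic of such a normaliser:
\begin{equation}\label{eq:basic}
\beta=2^{1-em-s}Z_k\prod_{v\in T}\lambda_v.
\end{equation}
\end{defn}

If $\Gamma<\mathrm{Isom}(\matH^n)$ is a lattice, its preimage in $\Spin(f)(\matR)$ has Euler characteristic $\chi(\Gamma)$ or $\chi(\Gamma)/2$. Therefore \emph{the normalised volume of an arithmetic orbifold defined over $k$ is an integer multiple of a basic value over $k$.}

Every ideal class of $k$ contains an ideal of norm at most $\sqrt{D_k}$, so $h_k\leq D_k\zeta_k(2)\leq2^eD_k$. When $m\geq3$ we have $\lambda_v>4$, and \eqref{eq:fe} gives
\begin{equation}\label{eq:lower}
\beta\geq D_k^{m^2+m/2-1}\big(2^{-m-2}C_m\big)^e.
\end{equation}

\subsection{A forced divisor}\label{sec:forced}
In this subsection we suppose that $m\geq7$, and that one of the following holds:
\begin{enumerate}
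\item[(A)] $k=\matQ$ and $n\equiv4,6\pmod 8$;
\item[(B)] $k=\matQ(\sqrt5)$ and $n\equiv2\pmod4$.
\end{enumerate}
Then $m=u$ or $m=2u$, with $u\geq5$ odd. We denote by $\Phi_u$ the $u$-th cyclotomic polynomial, of degree $\varphi(u)$.

\begin{lemma}\label{lemma:forced}
For every basic value over $k$, one of the factors $\lambda_v$ is divisible by $\Phi_u(x)$, where $x=q_v$ if $m$ is odd and $x\in\{q_v^2,-q_v^2\}$ if $m$ is even.
\end{lemma}
\begin{proof}
The even Clifford algebra of $f$ is central simple over $k$, and is non-split at an even number of places. At a real place of signature $(a,b)$ it is split exactly when $a-b\equiv\pm1\pmod 8$. In both cases (A) and (B), it is thus non-split at exactly one real place. Hence it is non-split at some finite place $v$, and there $\Spin(f)$ is the non-split group of type $B_m$.

Write $q=q_v$. The maximal parahoric subgroups of this group have reductive quotients of type $B_j\times{}^2D_{m-j}$ with $0\leq j<m$, where ${}^2D_1$ is an anisotropic torus \cite{Tits}. The corresponding factor is
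$$\frac{\prod_{i=1}^m(q^{2i}-1)}{\prod_{i=1}^j(q^{2i}-1)\cdot(q^{m-j}+1)\prod_{i=1}^{m-j-1}(q^{2i}-1)}=(q^{m-j}-1)\binom mj_{q^2},$$
where the last term is a Gaussian binomial coefficient. The factor of any other parahoric subgroup is a multiple of one of these.

For $j=0$ we get $q^m-1$. This is divisible by $\Phi_u(q)$ if $m=u$, and by $\Phi_u(q^2)$ if $m=2u$. For $0<j<m$ the Gaussian coefficient is divisible by $\Phi_m(q^2)$. This equals $\Phi_u(q)\Phi_{2u}(q)$ if $m=u$, and $\Phi_u(-q^2)$ if $m=2u$.
\end{proof}

We must check that this divisor is not cancelled by the denominators of the zeta values. For even $j$, and for any $m$ and $k$, set
$$w(j)=2\prod_{(p-1)\mid j}p^{1+v_p(j)},\qquad W_k=\prod_{i=1}^mw(2ei).$$
By the theorem of von Staudt, $w(2i)$ is twice the denominator of $\zeta(1-2i)$. So
\begin{equation}\label{eq:N}
N_n=2^{-m}Z_\matQ W_\matQ.
\end{equation}
Let $r$ be the largest prime factor of $u$. We define $G_m=r\,(m+1)^2(2m+1)$, where the second factor is omitted if $m+1$ is not prime, and the third is omitted if $2m+1$ is not prime.

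\begin{lemma}\label{lemma:cyclo}
Let $x$ be as in Lemma \ref{lemma:forced}. Then $\Phi_u(x)$ is odd and greater than $|x|^{\varphi(u)}/4$. Moreover:
\begin{enumerate}
\item in case (A), $\gcd(\Phi_u(x),W_k)$ divides $G_m$, and $\Phi_u(x)$ does not divide $W_k$;
\item in case (B), $\Phi_u(x)$ does not divide $W_k$ if $m$ is sufficiently large.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\Phi_u(x)=x^{\varphi(u)}\prod_{t\mid u}(1-x^{-t})^{\mu(u/t)}$, and $\prod_{t\geq1}(1-2^{-t})>1/4$. This gives the lower bound. It is classical that a prime dividing $\Phi_u(x)$ either equals $r$ and divides it only once, or is congruent to $1$ modulo $2u$.

In case (B), the only primes congruent to $1$ modulo $2m$ that can divide $W_k$ are $2m+1$ and $4m+1$, each with exponent one. The greatest common divisor of $\Phi_u(x)$ and $W_k$ is then at most $m(2m+1)(4m+1)$, which is less than $2^{\varphi(m)}/4$ for large $m$.

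In case (A), the only primes congruent to $1$ modulo $2u$ that can divide $W_k$ are $m+1$, with exponent two, and $2m+1$, with exponent one. This proves the first claim. It remains to see that $\Phi_u(x)$ does not divide $G_m$.

Write $\varphi=\varphi(u)$, and recall that $u\leq\varphi^{3/2}$ for odd $u\geq5$. Suppose that $\varphi\geq16$. If $m$ is odd, then $G_m\leq u(2u+1)\leq3\varphi^3<2^\varphi/4$. If $m$ is even, then $|x|\geq4$ and $G_m\leq18u^4\leq18\varphi^6<4^\varphi/4$. In both cases $\Phi_u(x)>G_m$.

The values of $m$ with $\varphi<16$ are the following:
$$\begin{array}{c|cccccccccc}
m&7&10&11&14&15&18&22&26&30&42\\ \hline
\varphi&6&4&10&6&8&6&10&12&8&12\\
G_m&7&605&253&203&155&40071&5819&689&293105&12943
\end{array}$$
Here $|x|^\varphi/4>G_m$, unless $m=15$ and $x=2$, or $m\in\{10,18,30\}$ and $x=\pm4$. In these cases we have $\Phi_{15}(2)=151$ and
$$\begin{array}{lll}
\Phi_5(4)=11\cdot31,&\Phi_9(4)=3\cdot19\cdot73,&\Phi_{15}(4)=151\cdot331,\\
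\Phi_5(-4)=5\cdot41,&\Phi_9(-4)=37\cdot109,&\Phi_{15}(-4)=61\cdot1321.
\end{array}$$
Each of these numbers has a prime factor greater than $2m+1$.
\end{proof}

\subsection{The greatest common divisor}
We return to an arbitrary even $n\geq4$.

\begin{defn}
Let $d(k)$ be the greatest common divisor of the normalised volumes of all the arithmetic $n$-manifolds defined over $k$.
\end{defn}

The next lemma shows that the divisors found above disappear from $d(k)$. The auxiliary prime in its proof is chosen as in Minkowski's bound for the order of a finite matrix group \cite{Serre}.

\begin{lemma}\label{lemma:gcd}
If $k$ is $\matQ$ or $\matQ(\sqrt5)$, then $2^{1-em}Z_kW_k$ is an integer multiple of $d(k)$. Moreover, $d(\matQ)$ divides $N_n$.
\end{lemma}
\begin{proof}
Fix a prime $p$ and a place $v$ of $k$ above it. By the classification of quadratic forms, there is an admissible $f$ that is split at every finite place other than $v$. Choose $P$ hyperspecial at all those places. Then $T\subset\{v\}$, and the product of the local factors is prime to $p$.

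Let $\ell\nmid10p$ be a prime that is a primitive root modulo $p^2$ if $p$ is odd, and is congruent to $3$ modulo $8$ if $p=2$. Then $v_p(\ell^j-1)=v_p(w(j))$ for every even $j$. Take a prime of $k$ above $\ell$, of norm $q\in\{\ell,\ell^e\}$. The principal congruence subgroup of $\Lambda_P$ at that prime is torsion-free, and its index divides $q^{m^2}\prod_{i=1}^m(q^{2i}-1)$. It defines a manifold $M$ with
$$v_p(\nu(M))\leq v_p(2^{1-em}Z_kW_k).$$
Since $p$ is arbitrary, the first claim follows. By \eqref{eq:N}, $d(\matQ)$ divides $2N_n$.

It remains to find one odd volume. By Siegel's formula \cite{RT97}, the group $\SO(n,1;\matZ)$ has normalised covolume $(2^m\pm1)2^{-m}Z_\matQ$. The kernel of its reduction modulo $3$ is torsion-free, and has index dividing $3^{m^2}\prod_{i=1}^m(3^{2i}-1)$. This last number has the same $2$-adic valuation as $W_\matQ$. So the normalised volume of the resulting manifold has $2$-adic valuation at most $v_2(N_n)=0$.
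\end{proof}

\section{Manifolds with prescribed volume}\label{sec:gluing}
This section is devoted to the following result. Together with Lemma \ref{lemma:gcd}, it implies Theorem \ref{teo:spectrum}.

\begin{teo}\label{teo:gluing}
Let $n\geq4$ be even and $k$ be totally real. Every sufficiently large multiple of $d(k)$ is the normalised volume of a hyperbolic $n$-manifold, which is cusped if $k=\matQ$ and closed otherwise.
\end{teo}

We first find arithmetic manifolds that contain embedded hypersurfaces and whose volumes have greatest common divisor $d(k)$. We then build a manifold with many copies of these hypersurfaces, along which the arithmetic manifolds can be inserted one at a time.

All hypersurfaces and boundaries below are totally geodesic. A gluing of finitely many complete finite-volume pieces along isometries of their boundary components is again complete. Indeed, the horospherical sections in a cusp match up if we require their intersections with the boundary components to have a fixed small $(n-2)$-dimensional volume.

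\subsection{The hypersurfaces}

\begin{lemma}\label{lemma:common}
Given admissible forms $f_1,\ldots,f_s$ over $k$, there are a form $f_0$ of rank $n$ and totally positive $a_i\in k$ such that each $f_i$ is similar to $f_0\oplus\langle a_i\rangle$.
\end{lemma}
\begin{proof}
Let $c(f)$ be the Brauer class of the even Clifford algebra of $f$. As the rank is odd, the Hasse-Minkowski theorem shows that admissible forms with the same class $c(f)$ are similar. The differences $c(f_i)-c(f_1)$ are trivial at the real places. Let $R$ be a non-empty finite set of finite places outside which they are all trivial.

The form $f_1$ represents every element of $k_v$ for $v\in R$. By weak approximation we can write $f_1\cong f_0\oplus\langle a_1\rangle$, where $a_1$ is totally positive and $\delta=(-1)^m\det f_0$ is a non-square at every place of $R$. Then $k(\sqrt\delta)$ splits $c(f_i)-c(f_1)$, so this class is that of a quaternion algebra $(b_i,\delta)$.

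At a real place where $\delta<0$ we have $b_i>0$, because the algebra is split there. At the other real places we can make $b_i$ positive by multiplying it by a norm from $k(\sqrt\delta)$. Finally, $c(f_0\oplus\langle a_1b_i\rangle)=c(f_1)+(b_i,\delta)$ by \cite[Chapter V]{Lam}. So we may take $a_i=a_1b_i$.
\end{proof}

In the next two lemmas, $f=f_0\oplus\langle a\rangle$ is admissible, and $M=\matH^n/\Gamma$ is an arithmetic manifold with $\Gamma<\SO(f)(k)$. We fix a $\Gamma$-invariant $\calO_k$-lattice on which the bilinear form $\langle\ ,\ \rangle$ of $f$ is integral. Let $H_0=y^\perp$ be the hyperplane defined by $f_0$, with $y$ in the lattice.

We will use the following observation. Let $z$ and $z'$ be space-like vectors of the lattice. If $(\gamma z)^\perp$ crosses $z'^\perp$ transversely in $\matH^n$, then $|\langle\gamma z,z'\rangle|<\sqrt{f(z)f(z')}$. The other conjugates of the algebraic integer $\langle\gamma z,z'\rangle$ are bounded by the Cauchy-Schwarz inequality. Hence:
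\begin{itemize}
\item[$(*)$] the products $\langle\gamma z,z'\rangle$, for $\gamma\in\Gamma$ such that the two hyperplanes cross, take finitely many values.
\end{itemize}

\begin{lemma}\label{lemma:cover}
For every positive integer $R$, there is a cover of $M$ of degree prime to $R$ in which $H_0$ projects to an embedded hypersurface.
\end{lemma}
\begin{proof}
Let $\ell$ be a large prime that splits completely in $k(\sqrt\delta,e^{\pi i/R})$, where $\delta=(-1)^m\det f_0$. Let $\mathfrak l$ be a prime of $k$ above it, and set
$$\Gamma'=\{\gamma\in\Gamma\ |\ \gamma y\equiv\pm y \bmod\mathfrak l\}.$$
The values in $(*)$ for $z=z'=y$ differ from $\pm f(y)$. For large $\ell$ they still do so modulo $\mathfrak l$. Hence two $\Gamma'$-translates of $H_0$ are equal or disjoint.

By strong approximation, for large $\ell$ the reduction of $\Gamma$ contains the commutator subgroup of $\SO(f,\mathbb F_\ell)$. It is therefore transitive on the vectors of norm $f(y)$. Since $\delta$ is a square modulo $\mathfrak l$, there are $\ell^m(\ell^m+1)$ such vectors. So $\Gamma'$ has index $\ell^m(\ell^m+1)/2$. This is congruent to $1$ modulo $R$, because $\ell\equiv1\pmod{2R}$.
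\end{proof}

\subsection{The connecting pieces}
Let $\Delta_0<\Gamma$ be the subgroup that preserves $H_0$ and each of its sides, and set $S=H_0/\Delta_0$. Let $\Lambda_0<\mathrm{Isom}(H_0)$ be the lattice of integral automorphisms of $f_0$. We let it act on $\matH^n$ preserving the sides of $H_0$. Note that $\Lambda_0$ depends only on $f_0$.

\begin{lemma}\label{lemma:connector}
There is a torsion-free subgroup $\Lambda_M<\Lambda_0$ of finite index with the following property. For every $\Lambda<\Lambda_M$ of finite index, there is a connected finite-volume hyperbolic manifold $K$ with boundary that has three distinct boundary components isometric to $S$, $H_0/\Lambda$ and $H_0/\Lambda$, and possibly others. If $k\neq\matQ$, then $K$ is compact.
\end{lemma}
\begin{proof}
We first build an infinite cover of $M$ containing the three hypersurfaces, and then pass to a finite one.

\paragraph{A free product.}
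Let $F_0\subset\matH^n$ be the Dirichlet polyhedron of $\Delta_0$ centred at a point $o_0\in H_0$. It is the preimage of a Dirichlet polyhedron of $S$ under the orthogonal projection to $H_0$, so it has finitely many sides. Choose closed half-spaces $U_1,U_2$ in the interior of $F_0$ and on the same side of $H_0$, such that $U_1$, $U_2$ and $H_0$ have pairwise disjoint closures in $\matH^n\cup\partial_\infty\matH^n$.

As $\SO(f)(k)$ is dense in $\SO(f)(\matR)$, for $j=1,2$ there is $g_j\in\SO(f)(k)$ such that $H_j=g_jH_0$ lies in $U_j$, at positive distance from $\partial U_j$. The complement of $U_j$ then projects into a ball of $H_j$, with some centre $o_j$ and radius $\rho_j$. By commensurability and residual finiteness, there is $\Lambda_M<\Lambda_0$ of finite index such that, for $j=1,2$, the group $g_j\Lambda_Mg_j^{-1}$ lies in $\Gamma$ and its non-trivial elements move $o_j$ by more than $2\rho_j$.

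Given $\Lambda<\Lambda_M$ of finite index, set $\Delta_j=g_j\Lambda g_j^{-1}$ and let $F_j$ be its Dirichlet polyhedron centred at $o_j$. The complement of the interior of $F_j$ lies in $U_j$. So the complements of the interiors of $F_0$, $F_1$ and $F_2$ are pairwise disjoint. By Klein's combination theorem, the three groups generate a free product
$$\Delta=\Delta_0*\Delta_1*\Delta_2<\Gamma$$
with fundamental polyhedron $F=F_0\cap F_1\cap F_2$. This polyhedron has finitely many sides, so $\Delta$ is geometrically finite.

The sets $H_j\cap F=H_j\cap F_j$ are pairwise disjoint, and each meets only the sides of $F$ that are paired by $\Delta_j$. Hence the three manifolds $H_j/\Delta_j$ embed disjointly in $\matH^n/\Delta$. Let $\tau$ be the union of the segments $[o_0,o_1]$ and $[o_0,o_2]$. It lies in the interior of $F$, and meets the three hyperplanes only at $o_0,o_1,o_2$.

\paragraph{A finite cover.}
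Call $\gamma\in\Gamma$ \emph{bad} if one of the following holds for some $i,j\in\{0,1,2\}$:
\begin{enumerate}
\item $\gamma H_i$ crosses $H_j$;
\item $\gamma H_i=H_j$, and either $i\neq j$ or $\gamma\notin\Delta_i$;
\item $\gamma H_i$ meets $\tau$, and $\gamma\notin\Delta_i$.
\end{enumerate}
We have just seen that no element of $\Delta$ is bad.

The pairs of lattice vectors with a given non-degenerate Gram matrix form finitely many $\Gamma$-orbits \cite[Theorem 6.9]{BHC}, and each $\Delta_j$ has finite index in the stabiliser of $H_j$ in $\Gamma$. By $(*)$, the elements of the first kind therefore lie in finitely many double cosets $\Delta_j\gamma\Delta_i$. Those of the other two kinds lie in finitely many cosets $\gamma\Delta_i$, because the $\Gamma$-orbit of $H_i$ is locally finite. So there are bad elements $\gamma_1,\ldots,\gamma_t$ such that every bad element lies in some $\Delta\gamma_l\Delta$.

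By Bergeron, Haglund and Wise \cite{BHW}, every geometrically finite subgroup of an arithmetic lattice of this type, cocompact or not, is an intersection of subgroups of finite index. So there is $\Gamma'<\Gamma$ of finite index that contains $\Delta$ and none of the $\gamma_l$. It contains no bad element at all.

Thus the three manifolds $H_j/\Delta_j$ embed in $\matH^n/\Gamma'$ as disjoint two-sided hypersurfaces, and the image of $\tau$ meets them only at the images of $o_0,o_1,o_2$. We cut along them, and let $K$ be the component containing the image of $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:gluing}}
Choose finitely many arithmetic manifolds defined over $k$ whose normalised volumes have greatest common divisor $d(k)$. By Lemma \ref{lemma:common}, we may suppose that their forms are all of type $f_0\oplus\langle a\rangle$, with the same $f_0$. Applying Lemma \ref{lemma:cover} twice, we replace each of them by two covers of coprime degrees. We obtain manifolds $M_1,\ldots,M_s$ such that
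$$\gcd\big(\nu(M_1),\ldots,\nu(M_s)\big)=d(k)$$
and $H_0$ projects to an embedded hypersurface in each $M_i$.

Let $X_i$ be the result of cutting $M_i$ along that hypersurface, and let $S_i$ be the manifold $S$ of Lemma \ref{lemma:connector} for $M=M_i$. If the hypersurface is two-sided, then $\partial X_i$ consists of two copies of $S_i$, and $X_i$ may be disconnected. If it is one-sided, then $\partial X_i$ is a single copy of $S_i$, and $S_i$ has an isometric involution without fixed points.

\paragraph{The block.}
Set $\Lambda=\bigcap_i\Lambda_{M_i}$ and $\Sigma=H_0/\Lambda$. Lemma \ref{lemma:connector} gives pieces $K_i$, each with three marked boundary components $S_i$, $\Sigma$, $\Sigma$. Take a second copy $K_i'$ of each. Glue $K_1,\ldots,K_s,K_1',\ldots,K_s'$ in a row along the marked copies of $\Sigma$, leaving the first and the last copy free. Then glue every boundary component of $K_i$, other than the two marked copies of $\Sigma$, to the corresponding component of $K'_i$.

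We get a manifold $B$ with boundary $\Sigma\sqcup\Sigma$. It contains disjoint two-sided copies of $S_1,\ldots,S_s$, whose union has connected complement.

For $t\geq1$, let $B_t$ be the hyperbolic manifold obtained by gluing $t$ copies of $B$ in a cycle. It contains $t$ copies of each $S_i$. All of these are disjoint, and their union has connected complement. Moreover, $\nu(B_t)=tb$, where $b=\nu(B_1)$ is a positive integer.

\paragraph{The insertions.}
Cut $B_t$ along a copy of $S_i$. If $X_i$ has two boundary components, attach them to the two new boundary components. Otherwise, attach $X_i$ to one of the new components, and close up the other by the free involution of $S_i$. In both cases the result is a connected manifold without boundary, and the normalised volume has increased by exactly $\nu(M_i)$.

We can do this independently along all the copies of all the $S_i$. So every number
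\begin{equation}\label{eq:sum}
tb+\sum_{i=1}^s t_i\,\nu(M_i),\qquad 0\leq t_i\leq t,
\end{equation}
is the normalised volume of a hyperbolic manifold. The manifold is compact exactly when $k\neq\matQ$.

\paragraph{Conclusion of the proof.}
Let $V$ be a multiple of $d(k)$, and write it as an integer combination of the $\nu(M_i)$. Reducing the coefficients modulo $b$, we find $t_i\in\{0,\ldots,b-1\}$ such that $V-\sum_it_i\nu(M_i)=tb$ for an integer $t$. If $V$ is large then $t\geq b$, so $V$ has the form \eqref{eq:sum}. This proves Theorem \ref{teo:gluing}, and with it Theorem \ref{teo:spectrum}. \qed

\section{Non-arithmetic volumes}\label{sec:nonarith}
We now compare the volumes given by Theorem \ref{teo:gluing} with the arithmetic ones. We begin with those defined over $\matQ$.

\subsection{Proof of Theorem \ref{teo:density}}
Assume case (A) of Section \ref{sec:forced}, and write $d=d(\matQ)$. By Theorem \ref{teo:gluing},
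$$V_n(X)\geq X/d-O(1).$$

Let $M$ be a cusped arithmetic manifold. Then $\nu(M)$ is a multiple of a basic value; let $x$ be given by Lemma \ref{lemma:forced} for that value. For an odd prime $p$, equations \eqref{eq:basic} and \eqref{eq:N} give
$$v_p(\nu(M))\geq v_p(N_n)-v_p(W_\matQ)+v_p(\Phi_u(x)).$$
By Lemma \ref{lemma:gcd} we have $v_p(d)\leq v_p(N_n)$. As $\Phi_u(x)$ is odd, the integer $\nu(M)/d$ is divisible by
$$\kappa(x)=\Phi_u(x)\big/\gcd(\Phi_u(x),W_\matQ).$$
It follows that $A_n(X)\leq\sum_xX/(d\,\kappa(x))$, where $x$ runs over the values allowed by Lemma \ref{lemma:forced}. By Lemma \ref{lemma:cyclo},
$$\varepsilon_n\leq\sum_x\frac1{\kappa(x)}\leq4G_m\sum_{|x|\geq2}|x|^{-\varphi(u)}.$$
This tends to zero, because $G_m=O(m^4)$ and $\varphi(u)\geq(m/2)^{2/3}$.

For $n=14$, the number $x$ is prime and $G_7=7$. We have $\kappa(2)=127$ and $\kappa(3)=1093$, and $\kappa(x)\geq x^6/7$ in general. So
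$$\varepsilon_{14}\leq\frac1{127}+\frac1{1093}+7\sum_{x\geq5}x^{-6}<0.0097.\eqno\qed$$

\subsection{Fields of large degree}
For the other two theorems we must deal with all totally real fields at once. We do not count their volumes. Instead, we show that these volumes are rarely a fixed number times a prime.

\begin{prop}\label{prop:prime}
Let $m\geq7$ and let $\calK$ be a set of totally real fields. Suppose that the positive integer $E$ is not an integer multiple of any basic value over a field of $\calK$. Then the same is true of $Ep$ for infinitely many primes $p$.
\end{prop}
\begin{proof}
Suppose that $Ep=I\beta$, where $I$ is an integer and $\beta$ is a basic value over some $k\in\calK$. Write $|\zeta_k(1-2i)|=a_i/b_i$ in lowest terms. By \eqref{eq:basic},
\begin{equation}\label{eq:factor}
I\prod_{i=1}^ma_i\prod_{v\in T}\lambda_v=pY,\qquad\text{where}\quad Y=2^{em+s-1}E\prod_{i=1}^mb_i\leq 2^{e(m+2)}4^{|T|}ED_k\prod_{i=1}^mb_i.
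\end{equation}
The prime $p$ does not divide $I$, as otherwise $E$ would be a multiple of $\beta$. So it divides one of the factors $a_i$ or $\lambda_v$, and the product of all the other factors divides $Y$.

\paragraph{Finitely many fields.}
The other factors include at least one of $a_{m-1}$ and $a_m$, and all but at most one of the $\lambda_v$. We have $\lambda_v>4$, and both $a_{m-1}$ and $a_m$ exceed $D_k^{2m-5/2}50^{-e}$ by \eqref{eq:fe}. Hence
\begin{equation}\label{eq:disc}
D_k^{2m-7/2}\leq4E\,(50\cdot2^{m+2})^e\prod_{i=1}^mb_i.
\end{equation}

By Deligne and Ribet \cite{DR}, the denominator $b_i$ divides the largest integer $w$ such that $\mathrm{Gal}(k(\mu_w)/k)$ has exponent dividing $2i$. This Galois group has index at most $e$ in $(\matZ/w\matZ)^\times$. Its order is at most $2(2i)^{\omega(w)}$, where $\omega(w)$ is the number of prime factors of $w$. So
$$e\geq\frac{\varphi(w)}{2(2i)^{\omega(w)}}\geq c\sqrt w,$$
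with $c>0$ depending only on $m$. Therefore $\prod_ib_i=O(e^{2m})$.

Minkowski's inequality gives $D_k\geq(e^e/e!)^2\geq4^{e-1}$. Using it on the factor $D_k^{2m-4}$ in \eqref{eq:disc}, we get
$$D_k^{1/2}=O\big(e^{2m}\,(50\cdot2^{10-3m})^e\big),$$
with a constant depending only on $m$ and $E$. Since $50\cdot2^{10-3m}<1$, the discriminant is bounded independently of $p$. By Hermite's theorem, $k$ belongs to a finite set.

\paragraph{Few primes for each field.}
Fix $k$, and suppose that $p\leq X$. Only finitely many primes divide one of the $a_i$. If instead $p$ divides $\lambda_v$, then \eqref{eq:factor} gives $4^{|T|-1}\lambda_v\leq pY$, so $\lambda_v=O(X)$.

We have $\lambda_v\geq q_v^m-1$, and for each value of $q_v$ there are boundedly many types of parahoric subgroups. So there are $O(X^{1/m})$ possibilities for $\lambda_v$, each with $O(\log X)$ prime factors. In total, $O(X^{1/m}\log X)$ primes up to $X$ are excluded, and infinitely many primes remain.
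\end{proof}

\subsection{Proofs of Theorems \ref{teo:main} and \ref{teo:closed}}

\begin{proof}[Proof of Theorem \ref{teo:main}]
We claim that $E=2N_n$ is not an integer multiple of any basic value $\beta$, over any field $k$.

Let $k=\matQ$. If $E/\beta$ were an integer, then by \eqref{eq:basic} and \eqref{eq:N} the odd number $\Phi_u(x)$ of Lemma \ref{lemma:forced} would divide $W_\matQ$. This contradicts Lemma \ref{lemma:cyclo}.

Let $k\neq\matQ$. We show that $\beta>E$. We have $D_k\geq5^{e/2}$: this is clear for $e=2$, and follows from $D_k\geq4^{e-1}$ for $e\geq3$. By \eqref{eq:lower},
$$\beta\geq\xi_m^e,\qquad\text{where}\quad\xi_m=5^{(m^2+m/2-1)/2}\,2^{-m-2}\,C_m.$$
It is thus enough to prove that $\xi_m^2>2N_{2m}$ for all $m\geq7$. For $m=7$ we have $C_7>Z_\matQ/2>7\cdot10^{-14}$, so $\xi_7>100$, while $2N_{14}=1382$. For $m\geq8$, the denominator of $\zeta(1-2m)$ divides $4m(4^m-1)$, and $|\zeta(1-2m)|<2c_m$. Since $c_m>1/50$, we get
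$$\frac{N_{2m}}{N_{2m-2}}\leq8m\,4^mc_m\leq\frac{5^{2m-1/2}c_m^2}4=\frac{\xi_m^2}{\xi_{m-1}^2}.$$
The claim follows by induction.

By Proposition \ref{prop:prime}, for infinitely many primes $p$ the number $2N_np$ is not an integer multiple of the normalised volume of any arithmetic orbifold. Then neither is $N_np$. If $p$ is large, Theorem \ref{teo:spectrum} gives a cusped manifold of normalised volume $N_np$. We take this manifold if it is orientable, and its orientable double cover otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:closed}]
Let $k=\matQ(\sqrt5)$ and $E=2d(k)$. We claim that, for large odd $m$, the number $E$ is not an integer multiple of any basic value $\beta$ over a field $k'\neq\matQ$.

Let $k'=k$. If $E/\beta$ were an integer, then by Lemma \ref{lemma:gcd} so would be $2^{2-2m}Z_kW_k/\beta$. The odd number $\Phi_u(x)$ of Lemma \ref{lemma:forced} would then divide $W_k$, against Lemma \ref{lemma:cyclo}.

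Let $k'\neq k$. Then $D_{k'}\geq8$. For large $m$ we have $C_m\geq2^{m+2}$, so \eqref{eq:lower} gives
$$\beta\geq8^{m^2+m/2-1}\,2^{-2m-4}\,C_m^2.$$
On the other hand, by Lemma \ref{lemma:gcd} and \eqref{eq:fe},
$$E\leq Z_kW_k\leq4\cdot5^{m^2+m/2}\,C_m^2\,W_k.$$
The prime factors of $W_k$ are at most $4m+1$, and $v_p(2^{-m}W_k)\leq8m/(p-1)$. So $\log W_k=O(m\log m)$, and $\beta>E$ for all large $m$, uniformly in $k'$. This proves the claim.

We now apply Proposition \ref{prop:prime} to the set of all totally real fields other than $\matQ$. For infinitely many primes $p$, neither $2d(k)p$ nor $d(k)p$ is an integer multiple of the normalised volume of a closed arithmetic orbifold. If $p$ is large, Theorem \ref{teo:gluing} gives a closed manifold of normalised volume $d(k)p$. We pass to its orientable double cover if necessary.
\end{proof}

\end{document}
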